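# Ulam's liar game up to an additive constant, and the capacity of $q$-ary feedback codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal number of questions in the Rényi–Ulam game up to an absolute additive constant, for every size of search space, every number of lies and every alphabet size $q$. In particular, we determine the capacity of $q$-ary error-correcting codes with noiseless feedback, which was open for every $q\ge3$. We also determine the capacity when only a prescribed set of lies is permitted, which includes the Z-channel.

## 1. Introduction

A responder holds one of $M$ candidates. A question assigns to each candidate a letter from an alphabet of size $q$. The responder reports the letter of her candidate, but may lie up to $e$ times. Let $M_q(n,e)$ be the largest $M$ for which $n$ adaptive questions suffice to identify the candidate. Equivalently, $M_q(n,e)$ is the largest size of a length-$n$ code that corrects $e$ adversarial errors with noiseless feedback. The *capacity* is
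$$C_q(\delta)=\lim_{n\to\infty}\tfrac1n\log_q M_q(n,\lfloor\delta n\rfloor).$$

With $\varphi=(1+\sqrt5)/2$, put
$$(s,a,\tau)=\begin{cases}\big(3,\ \varphi,\ (3-\sqrt5)/4\big)&q=2,\\ \big(2,\ q-1,\ 1/q\big)&q\ge3.\end{cases}$$
Define
$$P(T,r)=q^{-T}\binom Tr(q-1)^r,\qquad U(T,r)=\sum_{k\le r}P(T,k),$$
and, for $n\ge se$,
$$B(n,e)=\min_{0\le j\le e}\frac1{U(n-sj,\,e-j)}.$$
The term $j=0$ is the Hamming bound. The other terms come from Berlekamp's translation bound.

### Previous results

Berlekamp [3] and Zigangirov [15] determined $C_2$.

For $q\ge3$, Ahlswede, Deppe and Lebedev [1] determined $C_q(\delta)$ for $\delta\ge1/q$. For $\delta<1/q$, their rubber method meets the Hamming bound only at countably many points. Lebedev [10] improved the method without closing the gap. The problem is recorded as open by Joshi et al. [9], who attain the Hamming rate with list decoding.

Sharp finite-length results are known in parts of the parameter range. They include the case of fixed $e$ [14, 11], and Berlekamp's tables for many lies together with their $q$-ary analogues [3, 5]. The general strategy of Rivest et al. [12] has an additive error that grows with $e$. I know of no earlier result with bounded additive error for all $M$ and $e$, even for $q=2$.

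Games with restricted lies were solved asymptotically for fixed $e$ by Dumitriu and Spencer [8]. For the Z-channel with linearly many errors, Deppe, Lebedev, Maringer and Polyanskii [7] gave upper and lower bounds on the capacity that do not match.

### New results

**Theorem 1.** For all $q\ge2$, $e\ge0$ and $n\ge se$,
$$q^{-53}B(n,e)\le M_q(n,e)\le(s-1)B(n,e).$$
If $e\le\tau(n+1)$, then moreover $M_q(n,e)\ge q^{-53}/U(n,e)$.

The lower bounds are new. The upper bound is classical [3, 2, 1], as is the fact that $M_q(n,e)\le s-1$ for $n\le se$.

**Corollary 2 (capacity).** With $H_q$ the $q$-ary entropy function,
$$C_q(\delta)=\begin{cases}1-H_q(\delta)&0\le\delta\le\tau,\\(1-s\delta)\log_q a&\tau\le\delta\le1/s,\\0&\delta\ge1/s.\end{cases}$$

The new case is $q\ge3$ and $\delta<1/q$.

**Corollary 3 (Ulam's problem).** Let $M\ge3$, and let $n^*$ be the least $n\ge se$ with $(s-1)B(n,e)\ge M$. The optimal number of questions lies between $n^*$ and $n^*+162$.

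Now suppose that only certain lies are permitted. Put $c(x,x)=0$. For $x\ne y$, put $c(x,y)=1$ if the answer $y$ is permitted when the truth is $x$, and $c(x,y)=\infty$ otherwise. Let $M_c(n,e)$ be the analogue of $M_q(n,e)$.

For $\lambda\ge0$, put $A_\lambda(x,y)=\exp(-\lambda c(x,y))$, read as $0$ when $c(x,y)=\infty$. Define
$$\psi(\lambda)=-\ln\min_\pi\max_y\sum_x\pi(x)A_\lambda(x,y),$$
where $\pi$ ranges over probability distributions. Call $c$ *confusable* if every two letters have a common answer of finite cost. Put $\psi^*(\lambda)=\min\{\psi(\lambda),\lambda\}$ if $c$ is confusable, and $\psi^*=\psi$ otherwise.

**Theorem 4.** If at least one lie is forbidden, then for $0<\delta\le1$,
$$\lim_{n\to\infty}\tfrac1n\ln M_c(n,\lfloor\delta n\rfloor)=F(\delta):=\sup_{\lambda\ge0}\big(\psi^*(\lambda)-\lambda\delta\big).$$
In particular, the Z-channel (the half-lie game) has capacity
$$(1+\delta)\log_2\frac2{1+\delta}+\delta\log_2\delta$$
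bits, so the lower bound of [7] is optimal.

Corollary 2 and Theorem 4 together give the capacity for every set of permitted lies. The constants are not optimized, and no claim is made about running time.

### The idea

We start from the strategy of Dagan, Filmus, Kane and Moran [6] for distributional twenty questions. There, a lie forces a run of identical truthful answers and is undone in last-in-first-out order. A tentative conclusion is tested until the answers reverse it, and failed tests are charged to the liar.

We make this charging exact: a failed verification costs *every* candidate one lie per $s$ questions, so it can be erased from the analysis. We then need to balance only those answers that select many objects, and a logarithmic potential does this with no accumulating loss.

Cancelling errors by runs goes back to Schalkwijk [13] and underlies the rubber method [1]. Our geometric "bundles" of candidates are suggested by Berlekamp's tables [3].

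## 2. Preliminaries

Each candidate has a *budget*, initially $e$. An answer *charges* every candidate that was assigned a different letter, reducing its budget by one. A candidate is *alive* while its budget is nonnegative. The questioner wins if at most one candidate is alive at the end. We write $T$ for the number of questions remaining.

Put $\rho=a^s$. Directly from the definitions,
$$1-\tau=\frac aq,\qquad \tau=\frac{(q-1)a}{q\rho},\qquad s\tau\le\frac23,\qquad \tau(1-\tau)\ge\frac1{4q},\qquad a\ge\max\{\varphi,\sqrt q\}.$$
Let $\beta_T(r)=\binom Tr\tau^r(1-\tau)^{T-r}$, which is zero outside $0\le r\le T$. Then
$$P(T,r)=a^{sr-T}\beta_T(r).\tag{1}$$

**The upper bound in Theorem 1.** We recall the proof. Two live candidates whose budgets sum to at least $T$ can both be kept alive: at each question, charge at most one of them, choosing one with positive budget.

We claim that the responder wins if $T\le sj$ and $s$ candidates have budget at least $j$. For $s=2$ this is immediate. For $q=2$ and $s=3$, she answers with the majority of the three, so at most one is charged per question. If one of them dies, first at question $t$, the other two have total budget at least $2j-(t-j-1)\ge T-t$. This proves the claim, and shows that $M_q(n,e)\le s-1$ for $n\le se$.

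After $n-sj$ uniformly random answers, the expected number of candidates with budget at least $j$ is $M\cdot U(n-sj,e-j)$. Against a winning strategy this is at most $s-1$. ∎

## 3. Verification with exact rollback

Let $G$ be the group generated by the letters subject to the relations $y^s=1$. It is a free product of cyclic groups. Each element $u$ has a unique *reduced word*, a word in the letters with no $s$ consecutive equal letters. Write $|u|$ for its length.

Inversion reverses the order of the runs and replaces each run $y^k$ by $y^{s-k}$. Hence $|u^{-1}|\ge|u|/(s-1)$.

**The script procedure.** Suppose $T\ge1$ questions remain. Give each candidate $i$ an *address* $u_i$, a reduced word of length $T$. Let $v\in G$ be the product of the answers since the procedure began. The *script* of $i$ is the reduced word $v^{-1}u_i$. Each question assigns to every candidate the first letter of its script.

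An answer $y$ deletes the first letter of a script if that letter is $y$. Otherwise it prepends the run $y^{s-1}$. So after $t$ answers, of which $k$ charged $i$,
$$|v^{-1}u_i|=T-t+sk.\tag{2}$$
In particular, scripts are nonempty while questions remain.

**Lemma 5.** Let $r_i$ be the budgets at the start of the procedure, and let $D_i=T-sr_i$.

1. If $v=1$ after $t$ answers, every candidate has been charged exactly $t/s$ times.
2. If $i$ is alive after all $T$ answers, the longest common prefix of $v$ and $u_i$ has length at least $D_i$.
3. If $i$ and $j$ are both alive after all $T$ answers and $r_i\ge r_j$, the longest common prefix of $u_i$ and $u_j$ has length at least $D_i+r_i-r_j$.

*Proof.* Part 1 follows from (2).

For part 2, write $v=pz$ and $u_i=pz'$, where $p$ is the longest common prefix and has length $\ell_i$. The concatenation of $z^{-1}$ and $z'$ is reduced. By (2),
$$sr_i\ge|z^{-1}|+|z'|\ge\frac{|v|-\ell_i}{s-1}+T-\ell_i.$$
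This gives $\ell_i\ge D_i$, and also $s\ell_i\ge(s-1)D_i+|v|$.

For part 3, we have $|v|\ge\ell_j\ge D_j=D_i+s(r_i-r_j)$. Therefore both $\ell_i$ and $\ell_j$ are at least $D_i+r_i-r_j$. ∎

A *bundle of level $r$* is a set of candidates whose budgets are all at most $r$, with at most $\lceil\rho^g\rceil$ members of budget $r-g$ for each $g\ge0$. Its *slack* is $T-sr$. When a whole bundle is assigned one letter, we update its level like a budget, and it remains a bundle.

**Lemma 6 (verification).** Suppose the candidates are partitioned into bundles of slack at least $15$. A question assigns a letter to each bundle, and the answer is a letter $y$ assigned to at most $100$ bundles. Then the questioner can continue so that one of the following happens:

- he wins; or
- for some $k\ge1$, after $sk$ questions including the first, every budget has dropped by exactly $k$.

*Proof.* Let $T$ and $r_i$ refer to the position before the first question. We give each candidate an address beginning with its assigned letter. The question already asked is then the first step of the script procedure.

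Let $A$ be the set of live candidates assigned $y$. We choose their addresses so that no two of them satisfy the conclusion of Lemma 5(3). The remaining addresses are otherwise arbitrary.

Consider the following random reduced word beginning with $y$, truncated to length $T$.

- For $q\ge3$, each new letter is uniform among those different from its predecessor.
- For $q=2$, the runs have independent lengths, equal to $1$ with probability $\varphi^{-1}$ and $2$ with probability $\varphi^{-2}$.

A specified prefix of length $\ell\ge1$ has probability at most $a^{1-\ell}$. For $q=2$, this is because the prefix determines complete runs of total length at least $\ell-1$.

Process $A$ in order of nonincreasing budget. When we reach $j$, each earlier $i$ forbids one prefix, of length $D_i+r_i-r_j\in[15,T]$. The prefixes forbidden by a bundle of level $r$ and slack $D\ge15$ have total probability at most
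$$\sum_{g=0}^{r-r_j}2a^{sg}\cdot a^{1-(D+sg)-(r-g-r_j)}\le\frac{2a^{1-D}}{1-1/a}<6\varphi^{-14}<\frac1{100}.$$
So an admissible address for $j$ exists.

Run the procedure, stopping if $v$ returns to $1$. If it does, Lemma 5(1) gives the second outcome. Otherwise $v$ begins with $y$ throughout, since each answer either appends a letter or deletes a suffix. By Lemma 5(2), every survivor then belongs to $A$. By Lemma 5(3), there is at most one survivor. ∎

## 4. The main strategy

**Lemma 7 (balancing).** Any finite family of numbers $x_i\in(0,1)$ can be partitioned into $q$ classes, possibly empty, with the following property. If a class $A$ has more than $100$ members and
$$\Delta_A:=\sum_{i\in A}\ln\big(1+(q-1)x_i\big)+\sum_{i\notin A}\ln(1-x_i)>0,$$
then $\Delta_A<1/40$, every $x_i$ is less than $1/4$, and $\sum_ix_i<4.1$.

*Proof.* Use the standard greedy rule: take the numbers in nonincreasing order, and put each in a class of smallest current sum.

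Let $\xi$ be the last number put in $A$, and let $L\xi$ be the sum of $A$ just before that. Then $L\ge100$, and every other class has sum at least $L\xi$. Hence
$$\sum_i x_i=(qL+1)\xi+E\qquad\text{for some }E\ge0.$$
Put $t=(q-1)\xi$ and $\eta(u)=u-\ln(1+u)\ge0$. Then
$$\Delta_A=t-E-\sum_{i\in A}\eta\big((q-1)x_i\big)-\sum_{i\notin A}\eta(-x_i).\tag{3}$$
For $u>0$, the ratio $\eta(u)/u$ is increasing and $\eta(u)\ge u^2/(2+2u)$. Also $\eta(-u)\ge\eta(u)$ for $0<u<1$.

The sum over $A$ in (3) is therefore at least $(L+1)\eta(t)$. Since $\Delta_A>0$, we get $(L+1)t<2+2t$. Thus
$$\Delta_A\le t<\frac2{L-1}<\frac1{40}.$$
Equation (3) also gives $E<t$ and $\eta(x_i)<t$ for every $i$. As $\eta(1/4)\ge1/40$, every $x_i$ is less than $1/4$. Finally, since $q\xi\le2t$ and $\xi\le t$,
$$\sum_ix_i\le2(L+1)t<\frac{4(L+1)}{L-1}<4.1.\qquad∎$$

Give a bundle of level $r$ the weight
$$W(T,r)=\sum_{g\ge0}\rho^gP(T,r-g)=a^{sr-T}\sum_{k\le r}\beta_T(k).\tag{4}$$
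This is positive exactly when $r\ge0$. The definition and Pascal's rule give
$$W(T,r)=\rho W(T,r-1)+P(T,r),\tag{5}$$
$$qW(T,r)=W(T-1,r)+(q-1)W(T-1,r-1)\qquad(T\ge1).\tag{6}$$
For $T\ge1$ and $r\ge0$, these imply
$$\frac{W(T-1,r-1)}{W(T,r)}\le\frac q{\rho+q-1}\le\frac12,\qquad \frac1q\le\frac{W(T,r)}{W(T-1,r)}\le1.\tag{7}$$
By (4) and Markov's inequality, $W(sr,r)\ge1-s\tau\ge1/3$. Together with (7), this gives
$$W(T,r)\ge q^{-14}/3\qquad\text{if }r\ge0\text{ and }T-sr\le14.\tag{8}$$

**Proposition 8.** If the candidates are partitioned into bundles of levels $r_i$ with $\sum_iW(T,r_i)\le q^{-41}$, then the questioner wins with $T$ questions.

*Proof.* The questioner maintains a *nominal* position $(T,(r_i))$ and an integer $k\ge0$, initially zero. The actual number of remaining questions is $T-sk$, and the actual levels are $r_i-k$. Nominal and actual slacks are therefore equal. Bundles with $r_i<0$ contain no live candidate and are discarded.

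Put $w_i=q^{41}W(T,r_i)$, using the nominal position. We maintain the invariant
$$\Phi:=\sum_i\ln(1+w_i)\le17.$$
Initially $\Phi\le1$. Since $q^{27}/3>\exp(17)$, the invariant and (8) imply that every bundle has slack at least $15$. In particular, if no actual questions remain, all actual levels are negative and the questioner has won.

Otherwise, put
$$x_i=\left(1-\frac{W(T-1,r_i-1)}{W(T,r_i)}\right)\frac{w_i}{1+w_i}\in(0,1),$$
and ask the question given by Lemma 7. Let $A$ be the class of bundles selected by the answer.

*If $|A|\le100$,* apply Lemma 6 to the actual position. Either the questioner wins, or he increases $k$ and leaves the nominal position unchanged.

*If $|A|>100$,* decrease $T$ by one, and decrease $r_i$ by one for each $i\notin A$. By (6), the quantity $1+w_i$ is multiplied by $1+(q-1)x_i$ for $i\in A$, and by $1-x_i$ for $i\notin A$. So $\Phi$ changes by exactly $\Delta_A$.

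The invariant is preserved if $\Delta_A\le0$. If $\Delta_A>0$, then (7) and Lemma 7 show that the old weights satisfy
$$\frac{w_i}{1+w_i}\le2x_i<\frac12,\qquad\text{so}\qquad w_i\le4x_i.$$
The new potential is then at most $4\sum_ix_i+\Delta_A<17$.

Each iteration uses at least one actual question, so the process ends in a win. ∎

## 5. The lower bound in Theorem 1

Applying Proposition 8 to singleton bundles already gives the rates in Corollary 2, but it can lose a factor of order $\sqrt n$. To avoid this loss, we first ask for the candidate without coding, and then form bundles.

### Binomial estimates

The sequence $\beta_N$ is log-concave, with a mode at $\kappa_N=\lfloor\tau(N+1)\rfloor$. Put $\mu_N=\beta_N(\kappa_N)$.

**Lemma 9.** For every $N\ge0$:

1. $\mu_N\ge1/(3\sqrt{N+1})$.
2. If $z\le\kappa_N$, then $\sum_{g\ge0}\beta_N(z-g)\le3\sqrt{N+1}\,\beta_N(z)$.
3. There is an integer $h\ge\sqrt{(N+1)/(8q)}$ such that $\beta_N(\kappa_N+g)\ge\mu_N/2$ for $0\le g<h$. In particular, $\mu_N\le2/h$.

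*Proof.* (1) By Chebyshev's inequality, mass at least $3/4$ lies within $\sqrt N$ of the mean. That interval contains at most $2\sqrt N+1\le\sqrt{5(N+1)}$ integers.

(2) The case $z<0$ is trivial. Otherwise, log-concavity gives $\beta_N(z-g)/\beta_N(z)\le\beta_N(\kappa_N-g)/\mu_N$. Sum over $g$ and use (1).

(3) Put $\nu=\tau(1-\tau)(N+1)$, and let $h$ be the least positive integer with $h(h+1)>\nu$. Then $2h^2>(N+1)/(4q)$. We have
$$\frac{\beta_N(k+1)}{\beta_N(k)}=1-\frac{k+1-\tau(N+1)}{(k+1)(1-\tau)}.$$
At $k=\kappa_N+i$, this ratio is at least $1-(i+1)/\nu$. So for $0\le g<h$,
$$\frac{\beta_N(\kappa_N+g)}{\mu_N}\ge1-\frac{g(g+1)}{2\nu}\ge\frac12.\qquad∎$$

### Choice of parameters

Let $j\ge0$ be least with $e-j\le\kappa_{n-sj}$; clearly $j\le e$. Put $N=n-sj$ and $D=n-se$. If $j>0$, minimality gives $e-j+1>\kappa_{N+s}\ge\kappa_N$. Hence one of two cases holds:

- **(I)** $e-j=\kappa_N$;
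- **(II)** $j=0$ and $e+1\le\tau(n+1)$.

In both cases $D=N-s(e-j)\ge N-s\tau(N+1)$, so
$$D+1\le N+1\le3(D+1).\tag{9}$$
Define
$$B'=\frac1{P(N,e-j)}=\frac{a^D}{\beta_N(e-j)}.$$
Then $B'\ge B(n,e)$ and $q^{D/2}\le B'\le q^N$. If $e\le\tau(n+1)$, then $j=0$ and $B'\ge1/U(n,e)$. It therefore suffices to prove
$$M_q(n,e)\ge q^{-53}B'.\tag{10}$$

Put $m=\lfloor\log_qB'\rfloor-52$. If $m\le0$, then (10) is trivial. Otherwise $1\le m\le N$, and we show that the questioner wins with $q^m$ candidates.

Since $D<2(m+53)$, inequality (9) gives $N+1\le6(m+53)\le162(m+1)$. Let $h$ be the integer that Lemma 9(3) provides for $\beta_m$, and put $R=\sqrt{8q(N+1)/(m+1)}$. Then
$$\max\{1,\sqrt{N+1}/h\}\le R\le36\sqrt q.\tag{11}$$

### Forming bundles

Identify the candidates with the words of length $m$, and ask for their $m$ letters. Now $T=n-m$ questions remain. Whatever the answers were, the number of candidates with budget $e-k$ is
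$$f(k)=q^mP(m,k)=q^ma^{-m}\rho^k\beta_m(k).$$
Write $\kappa=\kappa_m$. The sequence $f(k)\rho^{-k}$ is nondecreasing up to $\kappa$ and is largest there. So $\alpha(k):=f(k)-\rho f(k-1)$ is nonnegative for $0\le k\le\kappa$, and $\alpha(0)=1$.

For each $0\le k\le\kappa$, create $\lceil\alpha(k)\rceil$ bundles of level $e-k$. They have room for all the candidates: for any $k\ge0$, with $k'=\min\{k,\kappa\}$,
$$\sum_{i=0}^{k'}\alpha(i)\rho^{k-i}=\rho^{k-k'}f(k')\ge f(k).$$

Let $S_0=\sum_{k=0}^\kappa\alpha(k)W(T,e-k)$. By (5), rounding up the numbers of bundles adds weight at most
$$\sum_{k\ge1}W(T,e-k)\le W(T,e)\le S_0.$$
So the total weight is at most $2S_0$. Summation by parts using (5), followed by (1) and (4), gives
$$S_0=\sum_{k<\kappa}f(k)P(T,e-k)+f(\kappa)W(T,e-\kappa)=q^ma^{-D}J,$$
where
$$J=\sum_{k<\kappa}\beta_m(k)\beta_T(e-k)+\mu_m\sum_{g\ge0}\beta_T(e-\kappa-g).$$

### Bounding the weight

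We claim that $J\le8R\,\beta_N(e-j)$.

In case (I), Lemma 9 and (11) give $J\le\mu_m\le2/h\le6R\mu_N$, as required.

In case (II), we have $N=n$ and $e-\kappa<\tau T$. So $d_g:=\beta_T(e-\kappa-g)$ is nonincreasing for $g\ge0$. By Lemma 9(2) and (11),
$$\sum_{g\ge h}d_g\le3\sqrt{T+1}\,d_h\le3R\sum_{g=0}^{h-1}d_g.$$
Lemma 9(3) now gives
$$\mu_m\sum_{g\ge0}d_g\le8R\sum_{g=0}^{h-1}\beta_m(\kappa+g)\,d_g.$$
Therefore $J\le8R\sum_k\beta_m(k)\beta_T(e-k)=8R\beta_n(e)$, which proves the claim.

The total weight is thus at most
$$\frac{16Rq^m}{B'}\le576\sqrt q\cdot q^{-52}<q^{-41}.$$
Proposition 8 applies. This proves (10) and Theorem 1. ∎

### The corollaries

*Proof of Corollary 2.* For $n\ge se$ we have shown that $q^{-53}B'\le M_q(n,e)\le2B'$. Take $e=\lfloor\delta n\rfloor$.

If $\delta\le\tau$, then $B'=1/P(n,e)=q^{n(1-H_q(\delta))+o(n)}$.

If $\tau<\delta\le1/s$, then case (I) holds for large $n$, so $B'=a^D/\mu_N$. Lemma 9 and (9) give the sharper statement
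$$M_q(n,e)=\Theta_q\big(\sqrt{n-se+1}\;a^{\,n-se}\big).$$

If $\delta>1/s$, then $M_q(n,e)\le2$ for large $n$. ∎

*Proof of Corollary 3.* Section 2 shows that at least $n^*$ questions are necessary.

For $T\ge sr$ and $1\le k\le r$, we have $P(T,k-1)/P(T,k)\le1/((s-1)(q-1))$. Hence
$$U(T+1,r)=\frac{U(T,r)+(q-1)U(T,r-1)}q\le\frac{s}{(s-1)q}\,U(T,r)\le q^{-1/3}U(T,r).$$
Thus $B(n+1,e)\ge q^{1/3}B(n,e)$. Theorem 1 now gives $M_q(n^*+162,e)\ge qB(n^*,e)\ge M$. ∎

## 6. Restricted lies: proof of Theorem 4

An answer $y$ now charges $c(x,y)$ to a candidate assigned $x$. Note that $0\le\psi^*\le\psi\le\ln q$. Implied constants in this section may depend on $q$.

### The questioner's strategy

Fix $\lambda\ge0$. Put $\sigma=\psi^*(\lambda)$, and let $\pi$ attain the minimum defining $\psi(\lambda)$.

Each candidate starts with weight $w_i=1/M$. In a *counted* round with answer $y$, the weight of a candidate assigned $x$ is multiplied by $\exp(\sigma)A_\lambda(x,y)\le q$. In an *uncounted* round it is multiplied by $A_\lambda(x,y)$. Again put $\Phi=\sum_i\ln(1+w_i)$, so initially $\Phi\le1$.

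**Ordinary rounds.** If every weight is at most $\exp(\sqrt n)$, play a counted round as follows. Put $p_i=w_i/(1+w_i)<1$ and $p=\sum_ip_i$. Cut the list of candidates into consecutive classes, one for each letter $x$, so that class $x$ has $p_i$-sum at most $\pi(x)p+1$.

By $\ln(1+u)\le u$, any answer $y$ increases $\Phi$ by at most
$$\sum_x(\pi(x)p+1)\exp(\sigma)A_\lambda(x,y)-p\le q^2.$$

**Verification.** Otherwise, choose a candidate $i$ with $w_i>\exp(\sqrt n)$.

- If $c$ is confusable, choose $x,y$ with $c(x,y)=\infty$. Assign $x$ to $i$ and $y$ to everyone else, and repeat until the answer is $y$. The round answered $y$ is uncounted and eliminates $i$. The earlier rounds are counted, and each multiplies the other weights by at most $\exp(\sigma-\lambda)\le1$.
- If $c$ is not confusable, choose letters $x,x'$ with no common answer. Assign $x$ to $i$ and $x'$ to everyone else for one uncounted round. Either $i$ is eliminated, or everyone else is and the game is won.

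A completed verification that does not win the game sets $w_i$ to zero and increases no other weight. It therefore decreases $\Phi$ by at least $\sqrt n$. Since $\Phi\ge0$, there are at most $(1+q^2n)/\sqrt n$ such verifications. So only $O(\sqrt n)$ rounds are uncounted.

After $n$ rounds, every live candidate consequently has weight at least $\exp(\sigma n-\lambda e-O(\sqrt n))/M$. On the other hand, every weight is at most $q\exp(\sqrt n)$, except possibly that of the one candidate under verification. Hence the questioner wins whenever
$$\ln M\le\sigma n-\lambda e-K\sqrt n,$$
for a suitable constant $K$. Taking the supremum over $\lambda$ gives the lower bound $F(\delta)$.

### The responder's strategy

By the minimax theorem, for each $\lambda$ there is a distribution $Q_\lambda$ on answers such that
$$\sum_yQ_\lambda(y)A_\lambda(x,y)\ge\exp(-\psi(\lambda))\qquad\text{for every }x.$$
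Fix a questioning strategy, a history, and a set of $N$ candidates. Under $m$ independent answers from $Q_\lambda$, each candidate's product of factors $A_\lambda$ has expectation at least $\exp(-m\psi(\lambda))$. So there are an answer sequence and a number $k\in\{0,\dots,m\}$ such that at least
$$\frac{N\exp(\lambda k-m\psi(\lambda))}{m+1}\tag{12}$$
of these candidates are charged exactly $k$.

The responder adjusts $\lambda$ according to her overspending, in the manner of Blackwell's approachability argument [4]. Fix $0<\delta'<\delta$, and put $m=\lceil n^{1/4}\rceil$ and $\varepsilon=n^{-1/2}$. She tracks a set of candidates with equal total charge, initially all $M$.

In the first $n\bmod m$ rounds, she answers the letter most common among the tracked candidates and keeps those that match. This costs a factor of at most $q^m$ and no charge.

She then sets $Z=0$ and performs $\lfloor n/m\rfloor$ stages. In each stage she takes $\lambda=\varepsilon Z^+$, where $Z^+=\max\{Z,0\}$.

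- If $\psi^*(\lambda)=\psi(\lambda)$, she plays $m$ rounds as in (12) and keeps the candidates charged exactly $k$.
- Otherwise $c$ is confusable and $\psi^*(\lambda)=\lambda$. She reserves $m$ rounds for the end of the game, keeps all tracked candidates, and sets $k=m$.

In either case she adds $k-\delta'm$ to $Z$. The logarithm of the number of tracked candidates changes by at least
$$\lambda k-m\psi^*(\lambda)-\ln(m+1)\ \ge\ \lambda(k-\delta'm)-mF(\delta')-\ln(m+1).$$
Since $|k-\delta'm|\le m$, the term $\lambda(k-\delta'm)$ is at least the change in $\varepsilon(Z^+)^2/2$ minus $\varepsilon m^2/2$. Summing over the stages, the final number $N$ of tracked candidates satisfies
$$\ln N\ge\ln M-nF(\delta')-O(n^{3/4}\log n)+\varepsilon(Z^+)^2/2.\tag{13}$$

As $N\le M$, it follows that $Z^+=O(n^{3/4})$. The common charge of the tracked candidates plus the number of reserved rounds is the sum of the values $k$. This sum is at most $\delta'n+Z^+$, which is at most $\lfloor\delta n\rfloor$ for large $n$.

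If $N\ge2$, the responder picks two tracked candidates. In each reserved round she gives an answer of finite cost for both, and both survive. So a winning questioning strategy forces $N=1$, and (13) yields
$$\ln M\le nF(\delta')+o(n).$$
The function $F$ is finite and convex on $(0,\infty)$, hence continuous. Letting $\delta'\uparrow\delta$ proves the upper bound.

### The Z-channel

Here the only permitted lie is $1\to0$. With $z=\exp(-\lambda)$,
$$\exp(-\psi(\lambda))=\min_{0\le p\le1}\max\{p,\ 1-p+pz\}=\frac1{2-z}.$$
Since $2-z\le1/z$, we have $\psi^*(\lambda)=\ln(2-z)$. The expression $\ln(2-z)+\delta\ln z$ is largest at $z=2\delta/(1+\delta)$, which gives the stated formula. ∎

## References

1. R. Ahlswede, C. Deppe, V. Lebedev. Non-binary error correcting codes with noiseless feedback, localized errors, or both. *ISIT*, 2006.
2. M. Aigner. Searching with lies. *J. Combin. Theory Ser. A* 74, 1996.
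3. E. R. Berlekamp. Block coding for the binary symmetric channel with noiseless, delayless feedback. In *Error Correcting Codes*, Wiley, 1968.
4. D. Blackwell. An analog of the minimax theorem for vector payoffs. *Pacific J. Math.* 6, 1956.
5. F. Cicalese, U. Vaccaro. Optimal strategies against a liar. *Theoret. Comput. Sci.* 230, 2000.
6. Y. Dagan, Y. Filmus, D. Kane, S. Moran. The entropy of lies: playing twenty questions with a liar. arXiv:1811.02177.
7. C. Deppe, V. Lebedev, G. Maringer, N. Polyanskii. Coding with noiseless feedback over the Z-channel. arXiv:2007.04026.
8. I. Dumitriu, J. Spencer. The liar game over an arbitrary channel. *Combinatorica* 25, 2005.
9. P. Joshi, D. McMorrow, Y. Zhang, A. J. Budkuley, S. Jaggi. Efficient and rate-optimal list-decoding in the presence of minimal feedback. arXiv:2511.04088.
10. V. S. Lebedev. Coding with noiseless feedback. *Probl. Inf. Transm.* 52, 2016.
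11. S. Muthukrishnan. On optimal strategies for searching in presence of errors. *SODA*, 1994.
12. R. L. Rivest, A. R. Meyer, D. J. Kleitman, K. Winklmann, J. Spencer. Coping with errors in binary search procedures. *J. Comput. System Sci.* 20, 1980.
13. J. P. M. Schalkwijk. A class of simple and optimal strategies for block coding on the binary symmetric channel with noiseless feedback. *IEEE Trans. Inform. Theory* 17, 1971.
14. J. Spencer. Ulam's searching game with a fixed number of lies. *Theoret. Comput. Sci.* 95, 1992.
15. K. Sh. Zigangirov. On the number of correctable errors for transmission over a binary symmetrical channel with feedback. *Probl. Inf. Transm.* 12, 1976.
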